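\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\wid}{width}

\begin{document}
\title{The directed landscape in a white noise potential\\ and the scaling limit of TASEP with weak site disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

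\begin{abstract}
Geodesics of the directed landscape have local times, so rough functions of position can be integrated along them. We study the nonlinear problem in which such an integral is added to the weight of every path and the maximization is carried out again. When the potential is a time-independent spatial white noise, we prove that the mollified problems converge after subtraction of deterministic constants. The limit is a new continuous directed metric. We then show that it is the scaling limit of exponential last passage percolation with i.i.d.\ columnar disorder of strength $n^{-1/3}$, for every bounded disorder law. Equivalently, it describes the fluctuations at density $1/2$ of TASEP with weak quenched site disorder, a model for which neither exact formulas nor explicit invariant measures are known. The proof combines spatial regularity of the geodesic local time, a sharp bound on the frequency of nearly optimal excursions, a covering theorem for near-geodesics obtained from the difference profile, and a quantitative law of large numbers along geodesics.
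\end{abstract}

\tableofcontents

\section{Introduction}

Planar last passage percolation (LPP) in an i.i.d.\ environment is expected to look, at large scales, like the directed landscape. Disorder that is frozen in time should behave differently. A geodesic returns many times to the same position, so it can profit repeatedly from one fluctuation of the medium, and even very weak disorder of this kind eventually competes with the Kardar--Parisi--Zhang (KPZ) fluctuations. This paper constructs the object that describes this competition.

\subsection{Directed landscape}
The directed landscape $\cL$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV} is a random continuous function on $\R^4_\uparrow=\{(x,s;y,t):s<t\}$ which obeys
\begin{equation}\label{e:comp}
\cL(x,s;y,t)=\max_z\{\cL(x,s;z,r)+\cL(z,r;y,t)\},\qquad s<r<t.
\end{equation}
The weight $\|\pi\|_\cL$ of a continuous path $\pi$ is the infimum, over partitions of its time interval, of $\sum_i\cL(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)$. For a continuous $U:\R\to\R$ of at most linear growth, the landscape in the potential $U$ is
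\begin{equation}\label{e:LU}
\cL^U(x,s;y,t)=\sup_{\pi(s)=x,\ \pi(t)=y}\Big\{\|\pi\|_\cL+\int_s^tU(\pi(r))\,dr\Big\}.
\end{equation}

\noindent\textbf{Geodesic local time.} In their study of the difference profile introduced in \cite{BGH}, Ganguly and Zhang \cite{GZ1} constructed the local time of a geodesic of $\cL$. In \cite{GZ2} they identified it as the limit of its lattice counterpart. Along a geodesic, the integral in \eqref{e:LU} is the pairing of $U$ with the local time, and this makes sense for potentials that are not functions. However, the supremum in \eqref{e:LU} ranges over paths that adapt to $U$. We show that it can nevertheless be defined, by renormalization, when $U$ is white noise.

\subsection{TASEP with site disorder}
Let $(v_x)_{x\in\Z}$ be i.i.d.\ and bounded, with mean zero and variance one. Fix $\beta>0$ and put
\[
V_n(x)=2^{1/6}\beta n^{-1/3}v_x .
\]
Consider the totally asymmetric simple exclusion process (TASEP) in which jumps from $x$ to $x+1$ have rate $1/(1+V_n(x))$. From the step initial condition, the time of the $i$th jump of the $j$th particle is the last passage time from $(1,1)$ to $(i,j)$ for the weights $\omega_{(i,j)}(1+V_n(i-j))$. Here the $\omega_p$ are i.i.d.\ $\mathrm{Exp}(1)$ and independent of $v$. Site disorder for TASEP is thus columnar disorder for LPP.

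Both forms of the problem have a long history in physics \cite{KH,TB,Kr}. The rigorous results concern mainly laws of large numbers. Sepp\"al\"ainen \cite{Se99} proved the hydrodynamic limit. Bahadoran and Bodineau \cite{BB} and Sly \cite{Sly} proved that the flux has a plateau around density $1/2$. A single slow site is treated in \cite{BSS,SSZ}.

The closest work on fluctuations is that of Corwin and Tsai \cite{CT}. For the \emph{weakly asymmetric} process with weak disorder they obtained the KPZ equation with an additional spatial white noise, by means of a microscopic Hopf--Cole transform. They asked what survives of the KPZ fluctuation theory when the asymmetry is not weak. We answer this for TASEP, at the disorder strength at which the two kinds of randomness compete. No linearizing transform is available there.

\section{Main results}

\subsection{The landscape in a white noise potential}
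Let $\xi$ be a white noise on $\R$, independent of $\cL$. A \emph{mollifier} is a function $\chi$ of bounded variation, supported in $[-1,1]$, with $\int\chi=1$. Put $\chi_\delta=\delta^{-1}\chi(\cdot/\delta)$ and $\xi_\delta=\xi*\chi_\delta$.

\begin{theorem}\label{t:cont}
For every $\beta>0$ there is a random continuous function $\cA^\beta$ on $\R^4_\uparrow$, measurable with respect to $(\cL,\xi)$, with the following property. For every mollifier there are deterministic constants $c_\delta$, with $|c_\delta|\le\delta^{-o(1)}$, such that
\[
\cL^{\beta\xi_\delta}(x,s;y,t)-c_\delta(t-s)\longrightarrow\cA^\beta(x,s;y,t)\qquad(\delta\to0)
\]
in probability, uniformly on compact sets. There is an absolute $\kappa>0$ such that on each compact set the error is $O(\delta^\kappa)$, outside an event whose probability decays faster than any power of $\delta$.
\end{theorem}

\subsection{The scaling limit}
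We label the vertex $(i,j)$ by its \emph{position} $x=i-j$ and its \emph{row} $t=j$, and from now on write vertices as $(x,t)$. For an up-right path $\gamma$ and $U:\Z\to\R$, set
\[
\omega(\gamma)=\sum_{p\in\gamma}\omega_p,\qquad A^U(\gamma)=\sum_{p\in\gamma}\omega_pU(x(p)),\qquad H^U(\gamma)=\sum_{p\in\gamma}(\omega_p-2)+A^U(\gamma).
\]
Let $T^U(p,q)$ be the maximum of $H^U$ over paths from $p$ to $q$, and call the maximizer a \emph{$U$-geodesic}. Subtracting $2$ at each vertex only centers the passage time. When $U=0$ we write $H$, $T$ and \emph{geodesic}.

Let $\gamma(t)$ be the position at which $\gamma$ enters row $t$. Then $T^U(x,s;y,t):=T^U((x,s),(y+1,t-1))$ is the best weight in the rows $[s,t)$ subject to $\gamma(s)=x$ and $\gamma(t)=y$, and it satisfies \eqref{e:comp} exactly. With $w_n=2^{5/3}n^{2/3}$, define
\[
\cL_n^U(x,s;y,t)=2^{-4/3}n^{-1/3}\,T^U(\lfloor w_nx\rfloor,\lfloor ns\rfloor;\lfloor w_ny\rfloor,\lfloor nt\rfloor).
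\]

\begin{theorem}\label{t:disc}
There are deterministic $m_n$, depending on $\beta$ and on the law of $v_0$, with $|m_n|\le n^{o(1)}$, such that
\[
\cL_n^{V_n}(x,s;y,t)-m_n(t-s)\Longrightarrow\cA^\beta(x,s;y,t)
\]
uniformly on compact sets. This holds jointly with the convergence of $\cL_n^0$ to $\cL$, and of the partial sums of $v$, scaled by $w_n$ in space and $w_n^{1/2}$ in height, to the Brownian motion with derivative $\xi$.
\end{theorem}

In particular this gives the joint limit law, at any finite number of times and places, of the jump times of the disordered TASEP. The limit does not depend on the law of the disorder. Our last result shows that it is a directed metric, and that it is not a rescaled directed landscape.

\begin{theorem}\label{t:prop}
The field $\cA^\beta$ has the following properties.
\begin{enumerate}
\item[(i)] Almost surely it satisfies \eqref{e:comp}.
\item[(ii)] For $\lambda>0$, the field $\lambda^{-1/3}\cA^\beta(\lambda^{2/3}x,\lambda s;\lambda^{2/3}y,\lambda t)$ has the law of $\cA^{\lambda^{1/3}\beta}$ plus a deterministic multiple of $t-s$.
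\item[(iii)] Given $\xi$, its increments over disjoint time intervals are independent and stationary in time. Unconditionally, $\cA^\beta(0,0;0,1)$ and $\cA^\beta(0,1;0,2)$ are not independent.
\end{enumerate}
\end{theorem}

\begin{rem}
The centering constants are not computed here. The power counting below suggests that $c_\delta$ grows like $\beta^2\log(1/\delta)$, as for the two-dimensional parabolic Anderson model \cite{HL}. We prove only the stated upper bound.
\end{rem}

\subsection{Key ideas in the proofs}
Write $\sigma=n^{-1/3}$. In $s$ rows a geodesic visits about $s^{2/3}$ positions, about $s^{1/3}$ times each, so the potential adds about $\sigma s^{2/3}$ to its weight. A detour of duration $s$ can thus be profitable if it costs less than $\sigma s^{2/3}$. Such a detour exists at a given time with probability about $\sigma s^{1/3}$. Over $n$ rows, the detours of this one scale gain
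\[
(n/s)\cdot\sigma s^{1/3}\cdot\sigma s^{2/3}=n^{1/3}.
\]
So every scale, down to the lattice, contributes as much as the KPZ fluctuations. We must show that the contribution of each small scale is deterministic up to a summable error. There are four ingredients.

\medskip\noindent\textbf{Cheap excursions.} We prove the probability bound just used, with its sharp exponent, for a geodesic with fixed endpoints. Following Ganguly and Hammond \cite{GH}, we exclude slender excursions by the Harris inequality and wide ones by a twin peaks estimate.

\medskip\noindent\textbf{Covering.} The pieces of the perturbed geodesic have endpoints that depend on the environment. We show that at a given time all near-geodesics are likely to avoid the non-constancy set of the difference profile. Their endpoints can then be moved to a coarse grid. The estimate uses the stationary comparison and queueing independence of Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS1,BBS2}. Other covering results, for exact geodesics, appear in \cite{MSZ,Bh}.

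\medskip\noindent\textbf{Regularization.} The local time has little mass at high frequencies. We prove this by shifting the environment, an idea from \cite{GZ2}. An induction on scales, similar in spirit to \cite{SSZ}, transfers the resulting bounds to perturbed geodesics.

\medskip\noindent\textbf{A law of large numbers.} What remains of the gain is a sum of bounded local terms along a geodesic. Qualitative laws of large numbers for such sums were obtained in \cite{MSZ,DSV}. We need a polynomial rate, which we get by cutting ladder excursions out of a random walk near its maximum.

\medskip\noindent{\large\textbf{Organization of the remaining text.}} Section \ref{s:prelim} collects known estimates. Section \ref{s:exc} treats excursions and covering, Section \ref{s:reg} regularization, and Section \ref{s:lln} the law of large numbers. Section \ref{s:step} removes one scale of the potential, and Section \ref{s:final} proves the three theorems.

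\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
In Sections \ref{s:prelim}--\ref{s:step}, $\ell\in[1,n^{2/3}]$ is an integer, later the length over which the potential is averaged. Set
\[
\e=\ell n^{-2/3},\qquad \sigma=n^{-1/3},\qquad\tau=\lceil\e^{20}n\rceil,\qquad\Omega=\{|x|\le\e^{-1}n^{2/3},\ |t|\le\e^{-1}n\}.
\]
Thus $\ell^{3/2}=\e^{3/2}n\ge1$. All statements are for small $\e$ and are \emph{uniform in $n$}.

We write $O(\e^\infty)$ for a quantity that is $O(\e^A)$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\e^\infty)$. We write $X\prec Y$ if for every $\eta'>0$, w.o.p.\ $X\le\e^{-\eta'}Y$ simultaneously for all the objects in question. Endpoints of paths always lie in $\Omega$. This set is covered by $\e^{-C}$ boxes of size $\tau^{2/3}\times\tau$, and every union bound below has $\e^{-C}$ terms.

We put $K=\e^{-\eta}$. Each statement involving $K$ holds for every sufficiently small $\eta>0$, and an exponent $C$ in $K^C$ is an absolute constant, independent of $\eta$. We may therefore apply a statement with any fixed power of $K$ in place of $K$. A scale $s$ is \emph{admissible} if $K^C\ell^{3/2}\le s\le n$ for a large enough $C$. We omit integer parts of large quantities.

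The \emph{duration} $|\gamma|$ of a path is the number of rows it meets. Its displacement $D(\gamma)$ is its last position minus its first, and $\wid(\gamma)$ is the diameter of its set of positions. For $\gamma$ from $p$ to $q$ let $\cost(\gamma)=T(p,q)-H(\gamma)$. A subpath costs no more than the whole path.

A \emph{$K$-pair} is a pair of endpoints with duration $N\ge\tau$ and $|D|\le KN^{2/3}$. A path is \emph{$K$-regular} if each subpath $\gamma'$ has $\wid(\gamma')\le K(|\gamma'|\vee\tau)^{2/3}$.

An \emph{excursion} from a geodesic $\pi$ is a path $e$, with at least three vertices, that meets $\pi$ exactly at its endpoints. We write $\pi_e$ for the part of $\pi$ with the same endpoints. Any path between two vertices of $\pi$ arises from $\pi$ by replacing some pieces $\pi_e$ by excursions $e$.

\subsection{Passage times and regularity}
\begin{lemma}\label{l:shape}
Consider pairs with duration $N\ge\tau$ and displacement $D$.
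\begin{enumerate}
\item[(a)] If $|D|\le N/2$, then $|T+(\sqrt{N+D}-\sqrt N)^2|\prec N^{1/3}$.
\item[(b)] If $|D|\le N/4$, a path $\gamma$ that joins the pair and deviates by $d$ from the chord has $d^2/N\prec\cost(\gamma)+N^{1/3}$.
\item[(c)] Every path has $\omega(\gamma)\prec(|\gamma|+|D(\gamma)|)\vee\tau$.
\item[(d)] For a fixed pair with $|D|\le N/2$ and $N$ large, $\E T\le-cN^{1/3}$, and $N^{-1/3}(T-\E T)$ has uniformly exponential tails.
\end{enumerate}
\end{lemma}
Parts (a) and (b) follow from \cite[Theorem 4.2 and Proposition C.8]{BGZ} by a union bound over parallelograms. Part (c) follows from (a) by enclosing the path in a square. Part (d) follows from the tail bounds of \cite{LR} and the Tracy--Widom limit \cite{Jo}, whose mean is negative. In particular, w.o.p.\ every $K$-pair has $|T|\le K^CN^{1/3}$.

\begin{lemma}\label{l:reg}
Let $0\le m\le1/K$, $|\gamma|\ge\tau$ and $|D(\gamma)|\le m|\gamma|$. Suppose that $\cost(\gamma')\le m^2|\gamma'|+|\gamma'|^{1/3}$ for all subpaths with $|\gamma'|\ge\tau$ and $|D(\gamma')|\le|\gamma'|/4$. Then subpaths of duration at most $N$, where $N\ge\tau$, have width $\prec mN+N^{2/3}$.
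\end{lemma}
\begin{proof}
Bisect $\gamma$ repeatedly. By Lemma \ref{l:shape}(b), a piece of duration $N$ deviates from its chord by $\prec mN+N^{2/3}$. So the slopes of its halves differ from its own by $\prec m+N^{-1/3}$. There are $O(\log\e^{-1})$ generations. As long as $N$ exceeds $\tau$ and an arbitrarily small power of $1/\e$, the slopes are therefore $\prec m+N^{-1/3}$ and stay below $1/4$. Every subpath is covered by a bounded number of pieces of comparable duration.
\end{proof}
Hence, w.o.p., the geodesic of every $K$-pair is $K^C$-regular, and it is $K^2$-regular if $N\ge K^6$.

\begin{lemma}\label{l:move}
W.o.p.\ the following holds for $K$-pairs of duration $N\ge K^C$ and for $\tau^{2/3}\le d\le KN^{2/3}$. Moving an endpoint by at most $d$ along its row changes $T$ by at most $K^Cd^{1/2}$. If $K^9d^{3/2}\le N/3$, the geodesic can be led to the new endpoint, losing at most $K^Cd^{1/2}$, by changing it only in the nearest $K^9d^{3/2}$ rows.
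\end{lemma}
\begin{proof}
Replace the part in those rows by a geodesic to the new endpoint. The old and the new part both join $K^3$-pairs, so Lemma \ref{l:shape}(a) bounds the loss. Exchanging the two endpoints gives the opposite inequality. For larger $d$ use Lemma \ref{l:shape}(a) directly.
\end{proof}

We also use the lattice form of the local time bound of \cite{GZ1}. Fix $N$ consecutive rows and a position. The largest number of visits to that position by a geodesic contained in these rows exceeds $MN^{1/3}$ with probability at most $Ce^{-cM}$; see \cite[Lemma 2.18]{GZ2} and \cite[Section 3]{SSZ}.

\begin{lemma}\label{l:occ}
W.o.p., for all $w\ge\ell$, $N\ge w^{3/2}$, all intervals $I$ of length $w$, and all $K$-regular geodesics $\pi$ with $|\pi|\le N$,
\[
\sum_{p\in\pi,\ x(p)\in I}(1+\omega_p)\le K^CwN^{1/3}.
\]
\end{lemma}
\begin{proof}
By Jensen's inequality the exponential tail survives averaging over the positions in $I$. So the number of visits to $I$ is $\prec wN^{1/3}$. Now cut $\pi$ into pieces of duration $w^{3/2}$. A piece that visits $I$ stays in an interval of length $CKw$, so at most $K^CN^{1/3}w^{-1/2}$ pieces do. Each has $\omega$-weight at most $K^Cw^{3/2}$.
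\end{proof}

\subsection{Busemann functions and the Gibbs property}
For $\rho\in(0,1)$ there are \emph{past Busemann profiles} $f_t^\rho$, defined up to a common additive constant, such that
\[
f^\rho_t(z)=\max_y\{f_s^\rho(y)+T(y,s;z,t)\},\qquad s<t.
\]
We use the following facts.
\begin{enumerate}
\item[(B1)] The increments of $f^\rho_t$ depend on the rows below $t$, and are i.i.d.\ $\mathrm{Exp}(\rho)-2$ \cite{Se18}.
\item[(B2)] For $\rho\in[1/3,2/3]$ and $N=t-s\ge\tau$, the maximizer satisfies $|z-y-N(\rho^2/(1-\rho)^2-1)|\prec N^{2/3}$ \cite{EJS}.
\item[(B3)] Let $\rho<\rho'$, and let $d_k-2$ and $b_k-2$ be the increments of $f_t^\rho$ and $f_t^{\rho'}$. By \cite{FS}, their joint law is given by the stationary queue
\[
d_k=b_k+(a_k-J_{k-1})^+,\qquad J_k=b_k+(J_{k-1}-a_k)^+,
\]
where the $a_k$ are i.i.d.\ $\mathrm{Exp}(\rho)$ and independent of $(b_k)$. By Burke's theorem, $(d_j)_{j\le k}$, $J_k$ and $(b_j)_{j>k}$ are independent, and $J_k\sim\mathrm{Exp}(\rho'-\rho)$.
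\item[(B4)] For $\rho=1/2$ we have $f_s(y)=\min_z\{f_t(z)-T^*(y,s;z,t)\}$. Here $T^*$ is a last passage time in the dual weights. It depends on the rows below $t$ and is independent of the increments of $f_t$. The minimizer satisfies $|z-y|\prec N^{2/3}$, because dual geodesics have the law of Busemann geodesics \cite{Se18,SS}.
\end{enumerate}
Rotating the lattice by $180^\circ$ gives the \emph{future profiles} $g_t^\rho$, which depend on the rows from $t$ upward. For $\rho=1/2$, all these profiles are centered random walks.

The point-to-point profile $z\mapsto T(x,s;z,t)+2z$ is, up to a constant, the top line of the Gelfand--Tsetlin pattern produced by the RSK correspondence. This pattern is uniform given its final shape; see \cite{DW}. We use the resulting \emph{Gibbs property}. Given the lower lines and the top line outside an interval, the top line inside is uniform among the increasing sequences that have the prescribed boundary values and lie above a given barrier.

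\section{Cheap excursions and covering}\label{s:exc}

\subsection{Excursions from a fixed geodesic}
In this subsection $\pi$ is the geodesic of a fixed $K$-pair of admissible duration $S$, and $t$ is a row at distance at least $S/K$ from both ends. Let $X(z)=f(z)+g(z)$ be the best weight of a path with $\gamma(t)=z$, split at row $t$. Its maximizer is $z_*=\pi(t)$.

\begin{lemma}\label{l:twin}
For $K^C\vee\tau^{2/3}\le r\le S^{2/3}$ and $h>0$,
\[
\PP\big[X(z)\ge X(z_*)-h\text{ for some $z$ with }|z-z_*|>2r\big]\le K^Chr^{-1/2}+O(\e^\infty).
\]
The same holds if $f,g$ are independent past and future profiles with $\rho=1/2$, and $X$ is restricted to an interval.
\end{lemma}
\begin{proof}
Assume $h\le r^{1/2}$, and partition $\Z$ into intervals $I$ of $r$ sites. Let $Y$ and $Y'$ be the increments of $f(z)+2z$ over the $r$ edges before and after $I$. Condition on $g$, on the lower lines, on $Y+Y'$, on the proportions in which $Y$ and $Y'$ are split among their edges, and on the rest of $f$, with only its increments retained inside $I$. Then $Y/(Y+Y')$ is $\mathrm{Beta}(r,r)$, conditioned to exceed a threshold. In the stationary case there is no threshold.

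Raising $Y$ by $u$ raises $X$ by $u$ on $I$, by at most $u$ on the two flanks, and not at all elsewhere. Hence $\{z_*\in I\}=\{Y>\theta\}$ for some $\theta$, and a near-tie as in the statement then forces $Y\le\theta+h$.

By Lemma \ref{l:move}, or by (B1), w.o.p.\ $Y$ and $Y'$ are within $K^Cr^{1/2}$ of $2r$ for all relevant $I$. Up to that level the hazard rate of $Y$ is at most $K^{C}r^{-1/2}$. So, off one exceptional event, the probability of a near-tie with $z_*\in I$ is at most $K^Chr^{-1/2}\PP[z_*\in I]$. Sum over $I$.
\end{proof}

\begin{prop}\label{p:exc}
For $\e^{10}n\le s\le S$ and $h>0$, the probability that some excursion from $\pi$ meets row $t$, has duration at least $s$, and costs at most $h$, is at most $K^Chs^{-1/3}+O(\e^\infty)$.
\end{prop}
\begin{proof}
We may assume that $h\le s^{1/3}$ and $s\le S/K$. Let $C_0$ be a large constant.

\smallskip\noindent\textbf{Case 1: $s\le K^{C_0}$.} Here $\tau=1$. A vertex $p$ lies on $\pi$ exactly when $\omega_p$ exceeds a threshold determined by the other weights, and the excess is the least cost of avoiding $p$. By the memoryless property, given $p\in\pi$, this cost is at most $h$ with probability at most $h$. An excursion meeting row $t$ avoids a vertex of $\pi$ within one row of $t$, and the expected number of such vertices is at most $K^C$.

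\smallskip\noindent\textbf{Case 2: $s>K^{C_0}$.} Put $k=K^9$, $s'=s/(5k)$, $t_i=t+is'$ and $r=K^{-C}s'^{2/3}$. The interior of the excursion $e$ crosses all the rows $t_1,\dots,t_{k+1}$, or all the rows $t_{-k-1},\dots,t_{-1}$. We treat the first case. If $|e(t_i)-\pi(t_i)|>2r$ for some $i$, Lemma \ref{l:twin} gives the bound.

Otherwise the part $e'$ of $e$ in the rows $[t_1,t_{k+1})$ avoids $\pi$, and is within $2r$ of it at each $t_i$. It costs at most $s^{1/3}$, so Lemma \ref{l:shape}(a) gives $H(e')\ge-K^5s^{1/3}$ w.o.p. For a deterministic $K^2$-regular path $\pi_0$, let $\mathcal E(\pi_0)$ be the event that a path with these three properties exists relative to $\pi_0$.

This event is increasing and depends only on the weights off $\pi_0$. Given the weights on $\pi_0$, the event $\{\pi=\pi_0\}$ is decreasing in the others. By the Harris inequality, $\PP[\mathcal E(\pi_0)\mid\pi=\pi_0]\le\PP[\mathcal E(\pi_0)]$.

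Unconditionally, Lemma \ref{l:move} and the choice of $r$ give, w.o.p.,
\[
H(e')\le\sum_{i=1}^kT(\pi_0(t_i),t_i;\pi_0(t_{i+1}),t_{i+1})+ks'^{1/3}/K .
\]
The summands are independent. By Lemma \ref{l:shape}(d) the right side is w.o.p.\ at most $-cks'^{1/3}\le-c'K^6s^{1/3}$. So $\PP[\mathcal E(\pi_0)]=O(\e^\infty)$.
\end{proof}

\subsection{Near-geodesics and the difference profile}
Fix a row $t$, a scale $N\ge K^C\tau$, and an interval $\cW$ of length $KN^{2/3}$. For $y\in\cW$ let
\[
F_y(z)=T(y,t-N;z,t),\qquad G_y(z)=T(z,t;y,t+N).
\]
Call $z$ \emph{$r$-flat} if all the difference profiles $F_y-F_{y'}$ and $G_y-G_{y'}$, for $y,y'\in\cW$, are constant on $[z-r,z+r]$. In that case all functions $\max_{y\in\cW}\{a_y+F_y\}$ have the same increments on this interval, whatever the numbers $a_y$. The same holds for $G$.

\begin{lemma}\label{l:flat}
Let $\tau^{2/3}\le r\le N^{2/3}$. With probability at least $1-K^C(rN^{-2/3})^{1/2}$, the point $\gamma(t)$ is $r$-flat for every path $\gamma$ with $\gamma(t-N),\gamma(t),\gamma(t+N)\in\cW$ and $\cost(\gamma)\le r^{1/2}$.
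\end{lemma}
\begin{proof}
Let $\mu=K^2N^{-1/3}$. Let $f^\pm$ and $g^\pm$ be the Busemann profiles at time $t$ with parameters $1/2\pm\mu$, labelled so that the sign $+$ marks the larger increments. By (B2) and path crossing, w.o.p.\ the increments of every $F_y$ lie between those of $f^-$ and $f^+$, up to distance $3N^{2/3}$ from $\cW$. The same holds for $G_y$ and $g^\pm$. Also, w.o.p.\ these four walks vary by at most $h=K^Cr^{1/2}$ on intervals of length $3r$.

Suppose that flatness fails for $F$ at $z=\gamma(t)$. Take $z_0\in r\Z$ with $[z-r,z+r]\subset[z_0,z_0+3r]$. For some $y,y'$, the function $F_y+G_{y'}$ at $z$ is within $r^{1/2}$ of its maximum. Hence:
\begin{enumerate}
\item[(1)] $f^++g^+$ exceeds its value at $z_0$ by at most $Ch$ on $[z_0-N^{2/3},z_0]$;
\item[(2)] $f^-+g^-$ exceeds its value at $z_0$ by at most $Ch$ on $[z_0,z_0+N^{2/3}]$;
\item[(3)] $f^+-f^-$ is not constant on $[z_0,z_0+3r]$.
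\end{enumerate}
In the notation of (B3), condition (3) says that $a_k>J_{k-1}$ for some $k$ in this interval. At the first such $k$ we get $J_{z_0}<\sum_{j=z_0+1}^{k}a_j-\sum_{j=z_0+1}^{k-1}b_j$. So (3) w.o.p.\ forces $J_{z_0}\le Ch$.

By (B3), applied to the past and to the future, the events (1), (2) and $\{J_{z_0}\le Ch\}$ are independent. A walk with these exponential steps and drift $O(\mu)$ stays below $Ch$ for $L$ steps with probability $O(h(L^{-1/2}+\mu))$. Also $\PP[J_{z_0}\le Ch]=O(h\mu)$. So the intersection has probability at most $K^C(rN^{-2/3})^{3/2}$. Sum over the $O(KN^{2/3}/r)$ values of $z_0$. Failure of flatness for $G$ is symmetric.
\end{proof}

\subsection{The covering theorem}
Let $s$ be admissible, and let $r=K^{-a}s^{2/3}$ for a large absolute constant $a$. The \emph{slabs} are the sets of rows $[js,(j+1)s)$. A \emph{grid geodesic} is the maximizer of $T(x,js;y,(j+1)s)$, where $x,y\in r\Z$ and $|x-y|\le2Ks^{2/3}$.

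Suppose that each grid geodesic is declared good or bad according to the weights $\omega$ in its own slab. A path is \emph{captured} in a slab if it crosses the slab and shares two vertices with one good grid geodesic, at distances between $s/(10K^2)$ and $s/K^2$ rows from the bottom and from the top respectively.

\begin{prop}\label{p:cover}
There is an absolute $C_1$ with the following property. Suppose that each grid geodesic is bad with probability at most $K^{-C_1}$. Then w.o.p.\ every $K$-regular path $\gamma$ with $|\gamma|\le Ks$, whose subpaths of duration at most $2s$ cost at most $K^{-C_1}s^{1/3}$, is captured in all but $K^{1/10}$ of the slabs it meets.
\end{prop}
\begin{proof}
Put $N=s/(10K^2)$ and $h=K^{-C_1}s^{1/3}$. Fix an interval $\cW$ of length $K^4s^{2/3}$, and consider paths in its middle third. Call a slab $[t_1,t_2)$ \emph{fine} if:
\begin{itemize}
\item the conclusion of Lemma \ref{l:flat} holds at $t_1$ and at $t_2$;
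\item all its grid geodesics starting in $\cW$ are good;
\item none of them has an excursion of duration at least $N$ and cost at most $h$ that meets row $t_1+N$ or row $t_2-N-1$.
\end{itemize}
There are at most $K^{2a+8}$ such grid geodesics. Choose $a$ and then $C_1$ large. By Lemma \ref{l:flat} and Proposition \ref{p:exc}, a slab is fine with probability at least $1-K^{-2}$. Slabs that are not adjacent are independent. So w.o.p., among any $K+1$ consecutive slabs and for each $\cW$ in a fixed covering family, at most $K^{1/10}-4$ are not fine.

Suppose that $\gamma$ crosses a fine slab with $N$ rows to spare at both ends. Choose grid points $x,y$ within $r$ of $\gamma(t_1),\gamma(t_2)$, and let $\pi$ be their geodesic. By flatness there are constants $\alpha,\alpha'$ such that, for all $z\in\cW$,
\begin{align*}
T(x,t_1;z,t_1+N)&=T(\gamma(t_1),t_1;z,t_1+N)+\alpha,\\
T(z,t_2-N;y,t_2)&=T(z,t_2-N;\gamma(t_2),t_2)+\alpha'.
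\end{align*}
Since $\pi$ is regular, it stays in $\cW$. Therefore $H(\pi)\le T(\gamma(t_1),t_1;\gamma(t_2),t_2)+\alpha+\alpha'$.

Let $\tilde\gamma$ agree with $\gamma$ on $[t_1+N,t_2-N)$, and join it to $x$ and $y$ by geodesics. Its weight is at least that of $\gamma$ in the slab plus $\alpha+\alpha'$. So $\cost(\tilde\gamma)\le h$. By the third condition, $\tilde\gamma$ meets $\pi$ within $N$ rows after $t_1+N$, and within $N$ rows before $t_2-N-1$. There $\tilde\gamma=\gamma$.
\end{proof}

\section{Regularization of the potential}\label{s:reg}

An \emph{$\ell$-kernel} is a function on $\Z$ supported in $[-\ell,\ell]$, with sum $1$ and total variation at most $B/\ell$, where $B\ge4$ is fixed. Fix two $\ell$-kernels $k,k'$, and put
\[
V=k*V_n,\qquad V'=k'*V_n,\qquad W=V-V'.
\]
Summation by parts and Hoeffding's maximal inequality give, for $U\in\{V,V',W\}$ and positions in $\Omega$,
\begin{equation}\label{e:V}
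|U(x)|\prec\sigma\ell^{-1/2}=\sigma^2\e^{-1/2},\qquad|U(x)-U(y)|\prec\sigma^2\e^2\quad\text{if }|x-y|\le\e^6n^{2/3}.
\end{equation}
On all of $\Z$ they give $|U(x)|\prec\sigma^2(\e^{-1/2}+|x|n^{-2/3})$.

Call an excursion \emph{short} if its duration is less than $2\e^{10}n$. These are harmless. Let $e$ be a short excursion that is a $U$-geodesic, with $U\in\{V,V'\}$, and let $e$ and $\pi_e$ be $K^C$-regular. By \eqref{e:V}, each potential varies by at most $u=\e^{3/2}\sigma^2$ on $e\cup\pi_e$. If $U_0$ is one of the values of $U$ there, then
\[
0\le H^U(e)-H^U(\pi_e)\le-(1+U_0)\cost(e)+2u\,\omega(\pi_e).
\]
It follows that, for $U'\in\{V,V',W\}$,
\begin{equation}\label{e:short}
\cost(e)+|A^{U'}(e)-A^{U'}(\pi_e)|\le C\e^{3/2}\sigma^2\omega(\pi_e).
\end{equation}

\subsection{Spatial regularity of the local time}
\begin{prop}\label{p:lt}
Let $\pi$ be the geodesic of a fixed $K$-pair of admissible duration $s$. Let $L(x)$ be the $\omega$-weight that it collects at position $x$, in the rows at distance at least $s/K$ from its ends. With $q=\ell s^{-2/3}$,
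\[
\E\|k*L\|_2^2\le K^Cs^{4/3},\qquad\E\|(k-k')*L\|_2^2\le K^Cs^{4/3}q^{1/12}.
\]
\end{prop}
\begin{proof}
Both squared norms are at most $C\omega(\pi)^2/\ell$, so events of probability $O(\e^\infty)$ can be ignored. The first bound follows from $\|k*L\|_\infty\le K^Cs^{1/3}$, given by Lemma \ref{l:occ}, and $\|L\|_1\le K^Cs$.

For the second we may assume that $q\le K^{-C}$. Write the squared norm as $\langle L,\psi*L\rangle$, where $\psi$ is supported in $[-2\ell,2\ell]$, has sum zero, and satisfies $|\psi|\le C/\ell$. Split the rows into $m=q^{-1/4}$ equal blocks, so that $L=\sum_iL_i$. By Lemma \ref{l:occ}, $|\langle L_i,\psi*L_j\rangle|\le K^C(s/m)^{4/3}$, and this remains true if $L_j$ is translated. The terms with $|i-j|\le2$ thus contribute at most $K^Cs^{4/3}m^{-1/3}$.

For $j\ge i+3$, let $t$ be the row midway between the two blocks, and let $0\le a<d:=q^{2/3}s^{2/3}$. Translate all weights in the rows from $t$ upward by $a$. Let $\pi^a$ be the new geodesic between the same endpoints, with local times $L_i^a$. These have the same joint law as the $L_i$.

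Translate the upper part of $\pi^a$ back by $a$, and repair both of its ends by Lemma \ref{l:move}. This changes $K^Cqs$ rows at each end, far from the two blocks. It gives a path $\gamma$ in the original environment that has lost at most $K^Cd^{1/2}$. The same surgery works in the opposite direction, so $\cost(\gamma)\le K^Cd^{1/2}$.

Away from the repaired rows $\gamma$ is a geodesic. By uniqueness of geodesics, an excursion of $\gamma$ from $\pi$ that meets block $i$ or block $j$ must therefore reach the repaired rows. It then meets a boundary row of that block and has duration at least $s/(K^Cm)$. By Proposition \ref{p:exc}, we have $L_i^a=L_i$ and $L^a_j=L_j(\cdot-a)$ except with probability $K^Cd^{1/2}(m/s)^{1/3}=K^C(qm)^{1/3}$.

Now average over $a$. The average of the translates of $\psi$ is bounded by $C/d$ and is supported on two intervals of length $O(\ell)$. By Lemma \ref{l:occ},
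\[
|\E\langle L_i,\psi*L_j\rangle|\le K^C(s/m)^{4/3}\big(\ell/d+(qm)^{1/3}\big).
\]
Since $\ell/d=q^{1/3}$, the total is at most $K^Cs^{4/3}(m^{-1/3}+mq^{1/3})=2K^Cs^{4/3}q^{1/12}$.
\end{proof}

\subsection{Perturbed geodesics}
Define
\[
\phi(s)=\sigma s^{2/3},\qquad\phi_W(s)=\sigma s^{2/3}\big(1\wedge\ell s^{-2/3}\big)^{1/24}+\sigma^2s .
\]
Both functions remain nondecreasing after division by $s^{1/2}$.

\begin{prop}\label{p:reg}
W.o.p.\ the following holds for $U\in\{0,V,V'\}$ and $\tau\le s\le n$. Every $K$-regular $U$-geodesic $\gamma$ in $\Omega$ with $|\gamma|\le s$ satisfies
\[
|A^V(\gamma)|+|A^{V'}(\gamma)|\le K^C\phi(s),\qquad|A^W(\gamma)|\le K^C\phi_W(s).
\]
If $|\gamma|\ge\tau$, then also $\cost(\gamma)\le K^C\phi(s)$.
\end{prop}
\begin{proof}
If $\pi$ is the geodesic with the endpoints of the $U$-geodesic $\gamma$, then
\begin{equation}\label{e:cost}
\cost(\gamma)\le|A^U(\gamma)|+|A^U(\pi)|.
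\end{equation}
So the last claim follows from the first. For $s\le K^C\ell^{3/2}$, both bounds follow from \eqref{e:V} and Lemma \ref{l:shape}(c). By subdivision, it suffices to reach the scale $n/K^{C_3}$ for some constant $C_3$.

Let $a(s)$ be the largest value of the quantity to be bounded, over the paths in the statement. Suppose that Proposition \ref{p:cover} applies at scale $s$. Suppose also that a captured slab contributes at most $b(s)$, apart from two end pieces of duration at most $s/K^2$. Then
\begin{equation}\label{e:rec}
a(Ks)\le K\,b(s)+2K\,a(s/K^2)+K^{1/10}a(s).
\end{equation}
Let $\varphi$ be $\phi$ or $\phi_W$. If $a\le M\varphi$ at the smaller scales, the last two terms total at most $3K^{-2/5}M\varphi(Ks)$. So the bound $a\le M\varphi$ propagates as long as $b(s)\le M\varphi(s)/K^2$. It is enough to run this induction along powers of $2$, taking $K$ to be one as well.

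\smallskip\noindent\textbf{Step 1: $U=0$.} Let $L$ be the local time of a grid geodesic in the rows at distance at least $s/K^2$ from its ends. Declare it good if the squared norms in Proposition \ref{p:lt}, for the reflected kernels, are at most $K^{C_1+1}$ times the bounds stated there. Given $\omega$, the potential terms in these rows are linear in the independent variables $v_x$. By Hoeffding's inequality they are w.o.p.\ at most $K^C\varphi(s)$ for all good grid geodesics. A captured geodesic coincides with the grid geodesic in these rows. So $b(s)\le K^C\varphi(s)$, and the induction closes.

\smallskip\noindent\textbf{Step 2: $U\in\{V,V'\}$.} We use Step 1 with a power of $K$ in place of $K$. It then covers all the unperturbed geodesics that occur below. Choose $C_2$ large compared with the resulting exponent, and assume $|A^V|+|A^{V'}|\le K^{C_2}\phi$ up to scale $2s$. By \eqref{e:cost}, subpaths of duration $s'\in[\tau,2s]$ cost at most $2K^{C_2}\phi(s')$. If $C_3$ is large, the cost hypothesis of Proposition \ref{p:cover} therefore holds.

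For each power of two $s'\in[\e^{10}n,s]$, consider the rows in $s'\Z$ at distance at least $s/(10K^2)$ from the ends of a grid geodesic $\pi$. Let $\nu(s')$ be the number of them met by an excursion of duration at least $s'$ and cost at most $K^{C_2+1}\phi(s')$. Declare $\pi$ good if
\[
\nu(s')\le K^{C_2+C}(s/s')\,\sigma s'^{1/3}\qquad\text{for all such }s'.
\]
By Proposition \ref{p:exc} and Markov's inequality, $\pi$ is bad with probability at most $K^{-C_1}$.

Between the two shared vertices, a captured $\gamma$ differs from $\pi$ by excursions. Each row meets at most two of them, so at most $2\nu(s')$ have duration in $[s',2s')$. By the induction hypothesis and Step 1, each of these changes $A^V$, $A^{V'}$ and $A^W$ by at most $K^{C_2+1}\phi(s')$. Sum over $s'$, and use \eqref{e:short} for the short excursions. The total change is at most
\[
K^{2C_2+C}\sigma^2s .
\]
The contribution of $\pi$ itself is bounded by Step 1. Thus $b(s)\le K^C\varphi(s)+K^{2C_2+C}\sigma^2s$.

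If $C_3$ is large, the last term is at most $\phi(s)$. This closes the induction for $V$ and $V'$. The same bound on $b(s)$ then closes it for $W$, with $M=K^{2C_2+C}$, because $\sigma^2s\le\phi_W(s)$.
\end{proof}

The regularity assumed in Proposition \ref{p:reg} does hold for macroscopic endpoints.

\begin{lemma}\label{l:macro}
Let $1\le\lambda\le\e^{-1/10}$ and $U\in\{V,V'\}$. Consider the pairs in $\{|x|\le\lambda n^{2/3},\ |t|\le Kn\}$ of duration at least $n/K$. W.o.p., for all of them the $U$-geodesic is $K^C\lambda$-regular, and $|T^U-T|\le K^C\lambda n^{1/3}$.
\end{lemma}
\begin{proof}
Suppose that the $U$-geodesic $\gamma$ deviates by $yn^{2/3}$ from its chord. By \eqref{e:cost}, Lemma \ref{l:shape} and the global bound on $U$, we have $y^2\le K^C(\e^{-1/2}+y)$. So $\gamma$ stays well inside $\Omega$.

Let $s_*=n/(K^C\lambda^3)$. We claim that for $\e n\le s\le s_*$, all subpaths of duration at most $s$ are $K$-regular. For $s=\e n$, apply Lemma \ref{l:reg} with $m=s^{-1/3}$. Its cost hypothesis follows from \eqref{e:V} and \eqref{e:cost}, because $\sigma^2\e^{-1/2}=\e^{1/6}m^2$.

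Assume the claim at scale $s$. By Proposition \ref{p:reg}, subpaths of duration $N\in[\tau,s]$ cost at most $K^C\phi(N)\le N^{1/3}$. A subpath of duration $N>s$ has slope at most $2Ks^{-1/3}$. By Lemma \ref{l:reg}, the geodesic with the same endpoints is $K^2$-regular up to scale $s$. Cut both paths into pieces of duration $s$, and use Proposition \ref{p:reg} and \eqref{e:cost}. The subpath costs at most
\[
K^C\sigma s^{-1/3}N\le(Ks)^{-2/3}N .
\]
Lemma \ref{l:reg} with $m=(Ks)^{-1/3}$ now gives the claim at scale $Ks$.

Finally, $|T^U-T|\le|A^U(\gamma)|\vee|A^U(\pi)|$, where $\pi$ is the geodesic. Cutting into pieces of duration $s_*$ proves both assertions.
\end{proof}

\section{A law of large numbers along geodesics}\label{s:lln}

Fix scales $s_1=\e^{1/10}n$ and $S=\e^{1/20}n$, with $S$ a multiple of $s_1$. Let $G$ be any measurable function, with $|G|\le1$, of an integer and of the weights in the rows $[0,s_1)$. For a path $\pi$, let $G_t(\pi)$ be $G$ evaluated at $\pi(t+s_1)-\pi(t)$ and at the weights seen from $(\pi(t),t)$.

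\begin{prop}\label{p:lln}
There is a constant $c\in[-1,1]$ such that for the geodesic $\pi$ of any $K$-pair spanning the rows $[0,S)$,
\[
\E\Big(\frac{s_1}S\sum_{0\le i<S/s_1}G_{is_1}(\pi)-c\Big)^2=O(1/K).
\]
\end{prop}
\begin{proof}
It suffices to prove
\begin{equation}\label{e:cov}
\E(G_{t'}(\pi)-c)(G_t(\pi)-c)=O(K^{-2})
\end{equation}
when $t'<t$ are at distance at least $S/K$ from each other and from the ends. Choose absolute constants $1\ll a_1\ll a_2\ll a_3$. With $\varrho(a)=K^{-a}S^{2/3}$, put
\[
r=\varrho(a_1),\quad s_2=\varrho(a_2)^{3/2},\quad r_3=\varrho(a_3),\quad M=\varrho(2a_3),\quad m=\varrho(4a_3).
\]
We take $\eta$ so small that $s_1^{2/3}\le\varrho(8a_3)$. All Busemann profiles in this proof have $\rho=1/2$.

\smallskip\noindent\textbf{Step 1: passing to stationary profiles.} Cut each edge of $\Z$ independently with probability $1/r$, and call the resulting intervals \emph{cells}. Let $f=f_t$ and $g=g_{t+s_1}$. For a cell $J$, let $(x_J,y_J)$ maximize
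\begin{equation}\label{e:opt}
f(x)+T(x,t;y,t+s_1)+g(y),\qquad x\in J,\quad|y-x|\le K^3s_1^{2/3}.
\end{equation}
Let $G_J$ be the corresponding value of $G$. Define $c=\E G_J$ for $J=[0,Z]$, where $\PP[Z=j]=r^{-1}(1-r^{-1})^j$.

Apply Lemma \ref{l:flat} at the times $t$ and $t+s_1$, with $N=S/K^2$, radius $Kr$, and a window of length $K^3S^{2/3}$. Outside probability $K^{C-a_1/2}$, the point-to-point profiles then have the same increments as $f$ and $g$, within distance $Kr$ of $\pi(t)$ and $\pi(t+s_1)$ respectively. Cells are w.o.p.\ shorter than $Kr/2$. So, outside probability $K^{-2}$, we have $G_t(\pi)=G_J$ for the cell $J$ that contains $\pi(t)$.

\smallskip\noindent\textbf{Step 2: resampling a slab.} Resample the rows $R=[t-s_2,t+s_2)$, and let $\hat\pi$ be the new geodesic. Let $\gamma$ follow $\hat\pi$ outside $R$, and a geodesic of the original weights inside $R$. By Lemma \ref{l:shape}(a), used in both environments, $\cost(\gamma)\le K^Cs_2^{1/3}$. Also $|\gamma(t)-\hat\pi(t)|\le K^Cs_2^{2/3}$.

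Below $R$, both $\gamma$ and $\pi$ are geodesics from the same point. If $G_{t'}(\hat\pi)\ne G_{t'}(\pi)$, an excursion of $\gamma$ therefore extends from row $t'+s_1$ to $R$. By Proposition \ref{p:exc} this has probability at most $K^{C-a_2/2}$. By Lemma \ref{l:twin}, $|\hat\pi(t)-\pi(t)|\le r/K^3$ outside probability $K^{C+(a_1-a_2)/2}$. The two points then lie in the same cell outside probability $K^{-3}$.

Let $\cF$ be generated by the cells and by the resampled environment. The left side of \eqref{e:cov} equals
\[
\E\sum_J\mathbf 1[\hat\pi(t)\in J]\,(G_{t'}(\hat\pi)-c)\,\E[G_J-c\mid\cF]+O(K^{-2}).
\]
We may restrict to cells starting in a window that contains $O(K^{a_1+3})$ of them on average. By translation invariance and Cauchy--Schwarz, it is enough to show, for $J=[0,Z]$, that
\begin{equation}\label{e:replica}
\E\big(\E[G_J-c\mid\cF]\big)^2=\E(G_J-c)(G'_J-c)=O(K^{-2a_1-10}).
\end{equation}
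Here $G_J'$ is computed from the same $J$ and the same boundary profiles $f^0=f_{t-s_2}$ and $g^0=g_{t+s_2}$, with fresh weights $\omega'$ in $R$. Call an event \emph{negligible} if its probability is $O(K^{-2a_1-10})$. We will construct independent variables $\hat G,\tilde G\in[-1,1]$ such that $\{G_J\ne\hat G\}$ and $\{G_J'\ne\tilde G\}$ are negligible. Since $\E G_J=c$, this gives \eqref{e:replica}.

\smallskip\noindent\textbf{Step 3: cutting out the maximum.} Normalize $f(0)=g(0)=0$. The symmetric walk $X=f+g$ has a maximizer $z_*$ on $J$. Split the sequence of increments of $(f,g)$ on $[0,z_*]$ into blocks, at the successive records of $X$. Do the same on $[z_*,Z]$, reading from $Z$ leftward.

Because $Z$ is geometric, the law of the sequence is proportional to a product over its terms, and hence over its blocks. So the left and the right blocks form two independent i.i.d.\ sequences of geometric length; this is the decomposition of \cite{GP}. By the Sparre Andersen theorem, the stopping probability is $r^{-1/2}$, and a block is longer than $L\le r$ with probability of order $L^{-1/2}$.

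Remove the $m^{1/2}$ blocks nearest to $z_*$ on each side. Outside a negligible event there are enough blocks, and the removed interval contains $[z_*-m/K,z_*+m/K]$ and has length at most $M$. Let $\tilde f,\tilde g,\tilde Z$ be the walks and the cell length that remain after the gap is closed. Given that there are enough blocks, the removed blocks are independent of $(\tilde f,\tilde g,\tilde Z)$. If there are not, we use an independent sample of both objects from this conditional law. W.o.p.\ $|\tilde f-f|$ and $|\tilde g-g|$ are at most $h:=KM^{1/2}$ at all positions in $\Omega$.

The objective in \eqref{e:opt} is within $K^Cs_1^{1/3}$ of $X(x)$. By Lemma \ref{l:twin}, the event $|x_J-z_*|>m/(2K)$ is negligible. Define $\hat G$ by maximizing \eqref{e:opt} over $|x-z_*|\le m/(2K)$, and set $\hat G=0$ if the removed interval is too short. Then $\{G_J\ne\hat G\}$ is negligible. Moreover $\hat G$ depends only on the removed blocks and on the weights in the rows $[t,t+s_1)$ seen from $z_*$.

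\smallskip\noindent\textbf{Step 4: stability of the second replica.} Use (B4), with $\tilde f$ and $\tilde g$ in place of $f$ and $g$, to define boundary profiles $\tilde f^0,\tilde g^0$ on $\cW=[-K^2r,K^2r]$. Take the minima over $2\cW$. These profiles are w.o.p.\ within $h$ of $f^0$ and $g^0$. Propagate them through $\omega'$ to the times $t$ and $t+s_1$. Then solve \eqref{e:opt} on $[0,\tilde Z]$ with the weights $\omega'$, and call the maximizer $(\tilde x,\tilde y)$ and the resulting value $\tilde G$. This variable depends on $(\tilde f,\tilde g,\tilde Z)$, on the dual weights and on $\omega'$. So it is independent of $\hat G$.

Let $(x',y')$ be the maximizer that defines $G'_J$, and let $X'$ and $z'_*$ be the walk and its maximizer in that replica. Outside negligible events, the following hold.
\begin{enumerate}
\item[(1)] The point $x'$ is within $m$ of $z_*'$, and at distance at least $K^Cs_2^{2/3}$ from the ends of $J$. Here we use Lemma \ref{l:twin} and $\PP[z_*'\le d]=O((d/r)^{1/2})$. In particular $x'\le\tilde Z$.
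\item[(2)] The optimal path through $(x',y')$ is a geodesic across $R$. Indeed, by (B2), regularity and (1), the geodesic with the same endpoints satisfies the constraints in \eqref{e:opt}.
\item[(3)] Both $x'$ and $y'$ are $r_3$-flat, for $N=s_2/2$ and the window $2\cW$. By (2) and Lemma \ref{l:flat}, this fails with probability at most $K^{Ca_2-a_3/2}$.
\item[(4)] We have $|\tilde x-z'_*|\le r_3/4$. Indeed, the two objectives differ by at most $2h$, so $X'(\tilde x)\ge X'(z_*')-5h$. Lemma \ref{l:twin} bounds the failure probability by $K^{C-a_3/2}$.
\end{enumerate}
By (3), the two objectives differ by a constant when $x$ and $y$ are within $r_3$ of $x'$ and $y'$. By (1) and (4), both maximizers lie in this region, and each is allowed in both problems. So they coincide, and $G'_J=\tilde G$.
\end{proof}

\section{Removing one scale of the potential}\label{s:step}

For $\kappa>0$, let $\cP_\e$ be the set of pairs in $\{|x|\le\e^{-\kappa}n^{2/3},\ |t|\le\e^{-\kappa}n\}$ with duration $N\ge\e^\kappa n$.

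\begin{prop}\label{p:step}
There is an absolute $\kappa>0$ with the following property. For any two $\ell$-kernels there is a deterministic number $\mathfrak c$ such that, w.o.p.,
\[
|T^V-T^{V'}-\mathfrak c\,\sigma^2N|\le\e^\kappa n^{1/3}\qquad\text{for all pairs in }\cP_\e .
\]
Moreover $|\mathfrak c|\le\e^{-o(1)}$ as $\e\to0$, uniformly in $n$ and in the kernels.
\end{prop}
\begin{proof}
Fix a small $\eta$, and then $\kappa\ll\eta$. Keep the scales $s_1$ and $S$ of Section \ref{s:lln}, and note that $\phi_W(s_1)\le2\sigma^2s_1$. Let $\gamma$ be the $V$-geodesic of a pair in $\cP_\e$. Apply Lemma \ref{l:macro} and Proposition \ref{p:reg} with powers of $\e^{-\kappa}$ in place of $K$. W.o.p.:
\begin{itemize}
\item $\gamma$ is $K^{1/10}$-regular;
\item its subpaths of duration $s\in[\tau,n]$ cost at most $K^{1/10}\phi(s)$;
\item its subpaths of duration at most $s_1$ have $|A^W|\le\Theta/2$, where $\Theta=2K^{1/10}\sigma^2s_1$.
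\end{itemize}

\smallskip\noindent\textbf{Step 1: a local functional.} The \emph{blocks} are the sets of rows $[is_1,(i+1)s_1)$. For endpoints spanning a block, let $\Delta$ be $T^V-T^{V'}$, computed with paths that stay within $Ks_1^{2/3}$ of the starting position, and then truncated to $[-\Theta,\Theta]$. Set $\Delta=0$ if there is no such path. Let $G=\Theta^{-1}\E[\Delta\mid\omega]$. Let $c$ be its constant from Proposition \ref{p:lln}, applied with $K^{C_1+3}$ in place of $K$.

Consider a grid geodesic $\pi$ at scale $S$, and the rows in $s_1\Z$ at distance at least $S/(10K^2)$ from its ends. \emph{Mark} such a row if, for some power of two $s'\ge\e^{10}n$, it meets an excursion of duration at least $s'$ and cost at most $K\phi(s')$. By Proposition \ref{p:exc}, a given row is marked with probability at most $K^C\sigma S^{1/3}=K^C\e^{1/60}$.

Declare $\pi$ good if at most a fraction $1/K$ of these rows is marked, and the average of $G$ along $\pi$ is within $1/K$ of $c$. Then $\pi$ is bad with probability at most $K^{-C_1}$.

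The value of $\Delta$ on a block of $\pi$ depends only on the $v_x$ within distance $2Ks_1^{2/3}$ of its start. Group the blocks by the interval of that length in which they start. Given $\omega$, groups four or more intervals apart are independent. By Lemma \ref{l:occ}, each group has at most $K^C(S/s_1)^{1/3}$ members. So by Hoeffding's inequality, the sum of $\Delta-\Theta G$ along $\pi$ is w.o.p.\ at most $K^C\Theta(S/s_1)^{2/3}$ in absolute value. Hence, w.o.p., every good $\pi$ satisfies
\begin{equation}\label{e:sum}
\sum_{\text{blocks of }\pi}\Delta=\big(c+O(1/K)\big)\Theta S/s_1 .
\end{equation}

\smallskip\noindent\textbf{Step 2: comparison.} Apply Proposition \ref{p:cover} to consecutive pieces of $\gamma$ of duration $KS$. The path is captured in all but a fraction $O(K^{-9/10})$ of its slabs. In each captured slab, between the two shared vertices, replace every short excursion by the corresponding part of the grid geodesic. Call the resulting path $\gamma^\circ$, and let $\gamma_i^\circ$ be its part in the $i$th block.

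By \eqref{e:short}, $H^V(\gamma)-H^V(\gamma^\circ)\le\e\sigma^2N$. By \eqref{e:short} again, together with \eqref{e:V} for the short excursions that cross the ends of a block, $|A^W(\gamma_i^\circ)|\le\Theta$. Let $T_i^{V'}$ be the passage time between the endpoints of $\gamma_i^\circ$. Superadditivity gives
\[
T^V-T^{V'}\le\sum_i\big(H^V(\gamma_i^\circ)-T_i^{V'}\big)+\e\sigma^2N .
\]
Every summand is at most $A^W(\gamma_i^\circ)\le\Theta$.

Consider a block that lies between the shared vertices of a captured slab, and whose two boundary rows are unmarked. At these rows $\gamma^\circ$ agrees with $\pi$, since an excursion of $\gamma$ that is not short would have marked them. Also $\gamma^\circ_i$ is one of the paths allowed in the definition of $\Delta$. So this summand is at most the value of $\Delta$ on the same block of $\pi$.

The remaining blocks form a fraction $O(K^{-9/10})$ of the total. By \eqref{e:sum},
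\[
T^V-T^{V'}\le\big(c+O(K^{-9/10})\big)\Theta N/s_1=\mathfrak c\,\sigma^2N+O(K^{-4/5}\sigma^2N),\qquad\mathfrak c:=2K^{1/10}c .
\]
The same argument along the $V'$-geodesic, with $-\Delta$ in place of $\Delta$, gives the matching lower bound. Since $\sigma^2N\le3\e^{-\kappa}n^{1/3}$ and $\kappa\ll\eta$, this proves the estimate.

Finally, apply the estimate to one pair of duration $n$, and compare with Lemma \ref{l:macro} for $\lambda=1$ and arbitrarily small $\eta$. This gives $|\mathfrak c|\le\e^{-o(1)}$.
\end{proof}

\section{The limit: Proofs of Theorems \ref{t:cont}, \ref{t:disc} and \ref{t:prop}}\label{s:final}

By \cite{DV}, we can couple the environments so that $\cL_n^0\to\cL$ almost surely, uniformly on compact sets. Independently, we couple the rescaled partial sums of $v$ to converge locally uniformly to the Brownian motion with derivative $\xi$.

\subsection{Continuous potentials}
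\begin{lemma}\label{l:cont}
Suppose that $u_n(x)=2^{2/3}n^{2/3}U_n(\lfloor w_nx\rfloor)$ converges locally uniformly to a continuous $U$, and that $\sup_x|u_n(x)|/(1+|x|)$ is tight. Then $\cL^U$ is continuous, and $\cL_n^{U_n}\to\cL^U$ in probability, uniformly on compact sets.
\end{lemma}
\begin{proof}
We work in rescaled units, with endpoints in a compact set, and all bounds are in the sense of tightness. By Lemma \ref{l:shape} with a fixed small $\e$, a path of cost $h$ stays within distance $O(1+h^{1/2})$ of the origin. Its potential term is then $O(1+h^{1/2})$. So maximizers have bounded cost.

Divide the time interval into $j$ equal parts. By Lemma \ref{l:shape}(a) and (b), as $n\to\infty$ and then $j\to\infty$, paths of bounded cost have oscillation $o(1)$ on each part, and collect $\omega$-weight $4+o(1)$ per row there. Their potential term is therefore uniformly close to the Riemann sum $\sum_iU(\gamma(t_i))(t_i-t_{i-1})$. The same holds for paths in $\cL$, by the shape bound \cite[Corollary 10.7]{DOV}.

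With the Riemann sum in place of the potential, the problem is a maximum over $j-1$ points in a compact set. This maximum converges because $\cL_n^0\to\cL$, and its limit is continuous in the endpoints.
\end{proof}

Given a mollifier and $\delta>0$, put $k_{n,\delta}(j)=\int_{j/w_n}^{(j+1)/w_n}\chi_\delta$ and $V_{n,\delta}=k_{n,\delta}*V_n$. For large $n$ this is an $\ell$-kernel with $\ell=4\delta n^{2/3}$. We have $2^{2/3}n^{2/3}\cdot2^{1/6}n^{-1/3}w_n^{-1/2}=1$. So summation by parts shows that Lemma \ref{l:cont} applies, and
\begin{equation}\label{e:fixed}
\cL_n^{V_{n,\delta}}\to\cL^{\beta\xi_\delta}\qquad(n\to\infty).
\end{equation}

\subsection{Proofs of Theorems \ref{t:cont} and \ref{t:disc}}
Let $b_j$ be the uniform kernel on $\{0,\dots,2^j-1\}$, so that $b_0*V_n=V_n$. Apply Proposition \ref{p:step} to each pair $(b_j,b_{j+1})$ with $\ell=2^{j+1}\le n^{2/3}$, taking $\mathfrak c=0$ when $\e$ is not small. Apply it also to the pair $(k_{n,\delta},b_j)$, where $2^j\in(2\delta n^{2/3},4\delta n^{2/3}]$.

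Let $c_n(\delta)$ be $2^{-4/3}$ times the sum of the constants along the chain from $k_{n,\delta}$ to the widest $b_j$. Define $c_n(0)$ in the same way starting from $b_0$, and put $V_{n,0}=V_n$. Then $|c_n(\delta)|\le\delta^{-o(1)}$ uniformly in large $n$, and $|c_n(0)|\le n^{o(1)}$. Set
\[
\cM_n^\delta=\cL_n^{V_{n,\delta}}-c_n(\delta)(t-s).
\]
Along a chain, the errors and the failure probabilities form geometric series, and the sets $\cP_\e$ grow as $\e$ decreases. So for $0\le\delta'\le\delta$ and all large $n$,
\begin{equation}\label{e:chain}
\PP\Big[\sup|\cM_n^{\delta'}-\cM_n^\delta|>C\delta^\kappa\Big]=O(\delta^\infty).
\end{equation}
The supremum is over the rescaled set $\cP_{4\delta}$, and the two fields may use different mollifiers.

Fix one law for $v_0$. Let $c_\delta$ be the limit of the bounded sequence $c_n(\delta)$ along a fixed nonprincipal ultrafilter. By \eqref{e:fixed}, the bound \eqref{e:chain} passes to the fields $\cL^{\beta\xi_\delta}-c_\delta(t-s)$. They are thus Cauchy in probability, at the stated rate. Their limit $\cA^\beta$ is continuous and does not depend on the mollifier. This proves Theorem \ref{t:cont}.

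Now let $v_0$ have any bounded law with mean zero and variance one. By \eqref{e:chain} with $\delta'=0$, \eqref{e:fixed} and Theorem \ref{t:cont}, the field
\[
\cL_n^{V_n}-\big(c_n(0)-c_n(\delta)+c_\delta\big)(t-s)
\]
is within $C\delta^\kappa$ of $\cA^\beta$ on a given compact set, with probability at least $1-O(\delta^\infty)-o(1)$ as $n\to\infty$. Let $\delta_n\to0$ slowly enough, and put $m_n=c_n(0)-c_n(\delta_n)+c_{\delta_n}$. This proves Theorem \ref{t:disc}.\qed

\subsection{Proof of Theorem \ref{t:prop}}
We first localize the geodesics. Let $(x,s;r;y,t)$ range over a compact set on which $s<r<t$. Let $z$ be the rescaled position at time $r$ of the $V_{n,\delta}$-geodesic from $(x,s)$ to $(y,t)$. We claim that, for small $\delta\ge0$ and large $\lambda$,
\begin{equation}\label{e:tight}
\limsup_{n\to\infty}\PP[\sup|z|>\lambda]\le C(\lambda^{-1}+\delta).
\end{equation}

Consider $|z|\in[\lambda,2\lambda]$, and define $\delta_\lambda$ by $(4\delta_\lambda)^{-\kappa}=10\lambda$. Suppose first that $\delta_\lambda\ge\delta\vee Cn^{-2/3}$. Use \eqref{e:chain} to compare $\cM_n^\delta$ with $\cM_n^{\delta_\lambda}$. Then use Lemma \ref{l:macro}, with $\eta\ll\kappa$, to compare the latter with $\cL_n^0$. By Lemma \ref{l:shape}(a), outside probability $O(\lambda^{-1})$,
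\[
\cM_n^\delta(x,s;z,r)+\cM_n^\delta(z,r;y,t)\le-c\lambda^2,\qquad\cM_n^\delta(x,s;y,t)\ge-\lambda^{3/2}.
\]
So no such $z$ lies on the geodesic. Sum over dyadic $\lambda$. All larger values of $|z|$ are excluded by the regularity in Lemma \ref{l:macro}, applied to $V_{n,\delta}$ itself. This proves \eqref{e:tight}.

\smallskip\noindent(i) The fields $\cL_n^{V_n}-m_n(t-s)$ satisfy the composition law. By \eqref{e:tight} with $\delta=0$, the maximizers are tight. So the law passes to the limit.

\smallskip\noindent(ii) By the scaling invariance of $\cL$ and of $\xi$, the stated rescaling of $\cL^{\beta\xi_\delta}$ has the law of $\cL^{\lambda^{1/3}\beta\xi_{\delta'}}$, where $\delta'=\lambda^{-2/3}\delta$. Both fields converge after their deterministic centerings. The difference of the two centerings must therefore converge, and (ii) follows.

\smallskip\noindent(iii) The first assertion is inherited from $\cL$. For the second, put $Y(\xi)=\cA^\beta(0,0;0,1)$, suppressing the dependence on $\cL$. Let $\zeta\ge0$ be smooth, compactly supported, and equal to $1$ on a large interval. By the Cameron--Martin theorem, the laws of $\xi$ and $\xi+\zeta$ are equivalent. So $Y(\xi+\zeta)$ is defined, and $Y(\xi+\zeta)\ge Y(\xi)$.

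By \eqref{e:tight}, with probability at least $1/2$ the $V_{n,\delta}$-geodesic from $(0,0)$ to $(0,1)$ stays where $\zeta*\chi_\delta=1$ during the times $[1/4,3/4]$. Take $\chi\ge0$, and use this path as a competitor after adding $\zeta$ to the noise. Letting $n\to\infty$ by Lemma \ref{l:cont}, and then $\delta\to0$, we get $Y(\xi+\zeta)\ge Y(\xi)+\beta/2$ with probability at least $1/2$.

Thus $Y(\xi+\zeta)$ and $Y(\xi)$ have different laws. By equivalence, the conditional law of $Y$ given $\xi$ is therefore not almost surely constant. The variables $\cA^\beta(0,0;0,1)$ and $\cA^\beta(0,1;0,2)$ are i.i.d.\ given $\xi$. So for some $a$, the indicators that they are at most $a$ have covariance $\operatorname{Var}(\PP[Y\le a\mid\xi])>0$.\qed

\begin{thebibliography}{99}
\bibitem{BB} C.~Bahadoran and T.~Bodineau. Quantitative estimates for the flux of TASEP with dilute site disorder. \emph{Electron. J. Probab.} 23 (2018).
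\bibitem{BBS1} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen. Non-existence of bi-infinite geodesics in the exponential corner growth model. \emph{Forum Math. Sigma} 8 (2020).
\bibitem{BBS2} M.~Bal\'azs, O.~Busani and T.~Sepp\"al\"ainen. Local stationarity in exponential last-passage percolation. \emph{Probab. Theory Related Fields} 180 (2021).
\bibitem{BGH} R.~Basu, S.~Ganguly and A.~Hammond. Fractal geometry of Airy$_2$ processes coupled via the Airy sheet. \emph{Ann. Probab.} 49 (2021).
\bibitem{BGZ} R.~Basu, S.~Ganguly and L.~Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. \emph{Comm. Math. Phys.} 383 (2021).
\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
\bibitem{Bh} M.~Bhatia. Geodesic switches and exceptional times in dynamical Brownian last passage percolation. arXiv:2510.27589.
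\bibitem{CT} I.~Corwin and L.-C.~Tsai. SPDE limit of weakly inhomogeneous ASEP. \emph{Electron. J. Probab.} 25 (2020).
\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).
\bibitem{DSV} D.~Dauvergne, S.~Sarkar and B.~Vir\'ag. Three-halves variation of geodesics in the directed landscape. \emph{Ann. Probab.} 50 (2022).
\bibitem{DV} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.
\bibitem{DW} A.~B.~Dieker and J.~Warren. On the largest-eigenvalue process for generalized Wishart random matrices. \emph{ALEA} 6 (2009).
\bibitem{EJS} E.~Emrah, C.~Janjigian and T.~Sepp\"al\"ainen. Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique. \emph{Probab. Math. Phys.} 4 (2023).
\bibitem{FS} W.-T.~Fan and T.~Sepp\"al\"ainen. Joint distribution of Busemann functions in the exactly solvable corner growth model. \emph{Probab. Math. Phys.} 1 (2020).
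\bibitem{GH} S.~Ganguly and A.~Hammond. The geometry of near ground states in Gaussian polymer models. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{GZ1} S.~Ganguly and L.~Zhang. Fractal geometry of the space-time difference profile in the directed landscape via construction of geodesic local times. arXiv:2204.01674.
\bibitem{GZ2} S.~Ganguly and L.~Zhang. Discrete geodesic local time converges under KPZ scaling. arXiv:2212.09707.
\bibitem{GP} P.~Greenwood and J.~Pitman. Fluctuation identities for random walk by path decomposition at the maximum. \emph{Adv. Appl. Probab.} 12 (1980).
\bibitem{HL} M.~Hairer and C.~Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{Jo} K.~Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).
\bibitem{Kr} J.~Krug. Phase separation in disordered exclusion models. \emph{Braz. J. Phys.} 30 (2000).
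\bibitem{KH} J.~Krug and T.~Halpin-Healy. Directed polymers in the presence of columnar disorder. \emph{J. Phys. I France} 3 (1993).
\bibitem{LR} M.~Ledoux and B.~Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010).
\bibitem{MSZ} J.~B.~Martin, A.~Sly and L.~Zhang. Convergence of the environment seen from geodesics in exponential last-passage percolation. arXiv:2106.05242.
\bibitem{SSZ} S.~Sarkar, A.~Sly and L.~Zhang. Infinite order phase transition in the slow bond TASEP. arXiv:2109.04563.
\bibitem{Se99} T.~Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.} 27 (1999).
\bibitem{Se18} T.~Sepp\"al\"ainen. The corner growth model with exponential weights. In \emph{Random Growth Models}, Proc. Sympos. Appl. Math. 75 (2018).
\bibitem{SS} T.~Sepp\"al\"ainen and X.~Shen. Coalescence estimates for the corner growth model with exponential weights. \emph{Electron. J. Probab.} 25 (2020).
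\bibitem{Sly} A.~Sly. Note on the flux for TASEP with general disorder. arXiv:1609.06589.
\bibitem{TB} G.~Tripathy and M.~Barma. Driven lattice gases with quenched disorder: exact results and different macroscopic regimes. \emph{Phys. Rev. E} 58 (1998).
\end{thebibliography}
\end{document}
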